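\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=(\roman*)}

\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \textit{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
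\newtheorem{defi}[theorem]{Definition}

\title{A sharp criterion for the density of horocycles on abelian covers of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-parameter horocycle flow on the frame bundle of a $\Z^d$-cover of a closed hyperbolic $3$-manifold whose fundamental group has no non-elementary Fuchsian subgroup. Each asymptotic velocity of a geodesic ray has an entropy between $0$ and $2$. We prove that if a ray has an asymptotic velocity of entropy greater than $1$, then every horocycle centered at its endpoint is dense.

The threshold is sharp. When all the asymptotic velocities have entropy less than $1$, almost every horocycle centered at the endpoint goes to infinity. It follows that the centers of the non-dense horocycles form a set of Hausdorff dimension exactly $1$.
\end{abstract}

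\section{Introduction}

A horosphere of $\hh^3$ is a Euclidean plane, and its straight lines are the horocycles. They are the orbits of a one-parameter unipotent flow, which descends, together with the geodesic flow, to the frame bundle of any hyperbolic $3$-manifold. Every horocycle is accompanied by a geodesic ray pointing to its center. We want to read the behaviour of the horocycle from that of the ray.

On surfaces this is classical. G.~Hedlund \cite{Hed} showed that all horocycles of a closed surface are dense. By theorems of P.~Eberlein \cite{Ebe} and F.~Dal'Bo \cite{Dal}, on any non-elementary surface a horocycle centered at a limit point is dense in the non-wandering set exactly when its ray is not almost minimizing. The remaining horocycles of geometrically infinite surfaces were studied by A.~Bellis \cite{Bel}. Their closures were classified on $\Z$-covers by J.~Farre, O.~Landesberg and Y.~Minsky \cite{FLM1,FLM2}, and new kinds of closures were built in \cite{DFLM}.

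In dimension three, Eberlein's criterion holds for whole horospheres, but it does not decide the fate of a single horocycle. Closures of horocycles are known in finite volume by M.~Ratner's theorem \cite{Rat}, and for certain acylindrical geometrically finite manifolds \cite{MMO,KL}. There are also results on generic horocycles \cite{MO,MS}. For abelian covers, \cite{OP} classifies the measures invariant under the full horospherical group, and \cite{FLM1,FLM2} describe some closures of horospheres. We know of no earlier criterion for the density of an individual horocycle on these covers. This paper gives one.

Let $M_0$ be a closed oriented hyperbolic $3$-manifold, and $M$ a connected regular cover with deck group $\Z^d$, $d\geq1$. Fix a smooth equivariant map $\tau:M\to\R^d$. The \emph{asymptotic cycles} of a geodesic ray $\xi(t)$ are the accumulation points of $\tau(\xi(t))/t$ as $t\to+\infty$. Likewise, a probability measure on $T^1M_0$ invariant under the geodesic flow has an asymptotic cycle, the mean of the derivative of $\tau$ along the flow. The cycles of these measures form a compact convex set $\cC\subset\R^d$. For $w\in\cC$, let $\Ent(w)\in[0,2]$ be the largest entropy of an invariant measure with cycle $w$.

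Our main result is the following.

\begin{theorem}\label{main}
Assume that $\pi_1(M_0)$ has no non-elementary Fuchsian subgroup. Let $x$ be a frame of $M$ whose geodesic ray has an asymptotic cycle $w$ with $\Ent(w)>1$. Then both halves of the horocycle of $x$ are dense in the frame bundle of $M$.
\end{theorem}

No recurrence is required, and the ray may escape linearly. For $d=1$ we have $\cC=[-v_{\max},v_{\max}]$, and the condition reads $\liminf|\tau(\xi(t))|/t<v_*$ for a critical speed $v_*>0$.

The assumption on $M_0$ passes to finite covers. It holds for every arithmetic manifold without immersed totally geodesic surface, for instance the Weeks manifold \cite[Sections 5.3 and 9.5]{MR}. By \cite{Agol}, such manifolds have finite covers that fiber over the circle, and finite covers with arbitrarily large first Betti number. So the theorem covers examples with every $d$, as well as doubly degenerate manifolds. Some assumption is needed, since a horocycle tangent to a closed totally geodesic surface of $M_0$ is never dense. We do not treat manifolds with non-elementary Fuchsian subgroups.

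\medskip
\textit{Question: can the threshold $1$ be lowered? For whole horospheres, any cycle in the interior of $\cC$ is enough.}
\medskip

It cannot. Below the threshold, the ray no longer determines the behaviour of the horocycle. Write $xm_\alpha$ for the frame $x$ rotated by the angle $\alpha$ about its ray.

\begin{theorem}\label{sharp}
Keep the assumption on $M_0$.
\begin{enumerate}
\item We have $\Ent<1$ on the boundary of $\cC$, hence also near it. In particular, $v_*<v_{\max}$ when $d=1$.
\item If all the asymptotic cycles of the ray of $x$ satisfy $\Ent<1$, then for almost every $\alpha$ the horocycle of $xm_\alpha$ leaves every compact set.
\item If one of these cycles is interior to $\cC$, then the horocycle of $xm_\alpha$ is dense for a residual set of $\alpha$.
\end{enumerate}
\end{theorem}

Together, the two theorems measure the failure of Hedlund's theorem. The answer depends neither on the manifold nor on the cover.

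\begin{coro}\label{dim}
Under the same assumption, the points of $\partial\hh^3$ that are centers of a non-dense horocycle form a set of Hausdorff dimension $1$. The frames with a non-dense horocycle form a set of Hausdorff dimension $5$, that is, of codimension $1$.
\end{coro}

The origin of the threshold is simple. To come back from far away, the horocycle must meet a fractal subset of the horosphere of dimension $\Ent(w)$. When this dimension exceeds $1$, the argument of Marstrand and Kaufman \cite{Kau} handles \emph{typical} lines. The same threshold appears for the same reason in \cite{MO}. Our problem is to handle \emph{every} line. Absolute continuity of projections, as in \cite{ARW}, still concerns almost every line of a given direction, and the stable intersections of \cite{MY} require a perturbation, which Mostow rigidity forbids here.

We pass from typical lines to all lines with a rigidity statement for random walks whose transition probabilities depend on the position (Proposition~\ref{rigid}). Its proof is inspired by Ratner's shearing argument and by the exponential drift of \cite{BQ,EL}, and it uses a closing argument by heights in the manner of \cite{LM}. The last step of the proof of Theorem~\ref{main} follows \cite{MMO}.

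\section{Notations and tools}

Put $G=\PSL_2(\C)$ and $H=\PSL_2(\R)$, and give $G$ a left-invariant metric. The frame bundles of $M_0$ and $M$ are $X_0=\Gamma_0\backslash G$ and $X=\Gamma\backslash G$. After a conjugation, the entries of $\Gamma_0$ lie in a number field \cite[Chapter 3]{MR}. Our assumption says that every subgroup of $\Gamma_0$ conjugate into $H$ is cyclic. We set
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
m_\alpha=\begin{pmatrix}e^{i\alpha/2}&0\\0&e^{-i\alpha/2}\end{pmatrix},\quad
n_\zeta=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix},\quad
\bar n_\omega=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix},
\]
and $b_t=a_{-t}$. The $a_t$, the $n_\zeta$ and the $\bar n_\omega$ form groups $A$, $N$ and $\bar N$. We put $U=\{n_s\}_{s\in\R}$ and $V=\{n_{iv}\}_{v\in\R}$. The ray of $x$ is $(xa_t)_{t\geq0}$ and its horocycle is $xU$. We have
\[
n_\zeta b_t=b_tn_{e^t\zeta},\qquad \bar n_\omega b_t=b_t\bar n_{e^{-t}\omega},\qquad m_\alpha n_\zeta=n_{e^{i\alpha}\zeta}m_\alpha .
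\]
If $g=\left(\begin{smallmatrix}\sa&\sbb\\ \scc&\sd\end{smallmatrix}\right)$ and $\lambda=\scc\zeta+\sd\neq0$, then
\begin{equation}\label{bruhat}
gn_\zeta=n_{g\cdot\zeta}\begin{pmatrix}\lambda^{-1}&0\\0&\lambda\end{pmatrix}\bar n_{\scc/\lambda}.
\end{equation}

We view $\tau$ as a proper Lipschitz function on $X$. The function $\psi_t(y)=\tau(yb_t)-\tau(y)$ descends to $X_0$. For $t\geq0$,
\begin{equation}\label{dist}
\psi_t(yg)=\psi_t(y)+O(1)
\end{equation}
when $g$ is a bounded lower triangular matrix, and when $g=n_\zeta$ with $|\zeta|=O(e^{-t})$. Unless stated otherwise, $C$ and $c$ denote positive constants that may change from line to line.

\medskip
\textbf{Entropy.} The set $\cC$ is symmetric and contains $0$ in its interior. We put $\Ent=-\infty$ outside $\cC$. The function $\Ent$ is even, concave and upper semicontinuous, and $\Ent(0)=2$. For $w$ interior to $\cC$, the maximum defining $\Ent(w)$ is attained by an ergodic measure \cite{BL}.

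We also use the following consequence of \cite{LY}. For an ergodic invariant measure on $X_0$ or $T^1M_0$, the conditional measures on the $N$-orbits and on the $\bar N$-orbits have dimension equal to the entropy. They are Dirac masses if the entropy is zero, and have no atom otherwise.

Let $Q=[0,1]+i[0,1]$.

\begin{prop}[Large deviations, \cite{Kif}]\label{ld}
For $W\subset\R^d$, let $\Lambda_t(y,W)$ be the area of $\{\zeta\in Q:\psi_t(yn_\zeta)\in tW\}$. Then
\begin{align*}
\liminf_{t\to\infty}\tfrac1t\log\inf_{y\in X_0}\Lambda_t(y,W)&\geq\sup_W\Ent-2&&\text{if $W$ is open},\\
\limsup_{t\to\infty}\tfrac1t\log\sup_{y\in X_0}\Lambda_t(y,W)&\leq\sup_W\Ent-2&&\text{if $W$ is closed}.
\end{align*}
\end{prop}

Kifer's theorem gives these rates for the Liouville measure. They pass to the squares $yn_Q$ by \eqref{dist}, since after a bounded time each of these squares crosses every box of a given finite cover of $X_0$.

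\begin{prop}[Equidistribution of horospheres, \cite{KM}]\label{equi}
There is $\kappa>0$ with the following property. For every rectangle $Q'\subset\C$, every Lipschitz function $\varphi$ on $X_0$ and every $y$, the mean of $\varphi(yn_\zeta b_t)$ over $\zeta\in Q'$ differs from the Haar mean of $\varphi$ by at most $C_{Q'}e^{-\kappa t}\|\varphi\|_{\mathrm{Lip}}$.
\end{prop}

\begin{prop}[Mixing on the cover, \cite{OP}]\label{mix}
Let $K\subset X$ be compact and $O\subset X$ be open and non-empty. For all large $t$ and all $y\in K$, the set $yn_Qb_t$ meets $O$.
\end{prop}

This follows from the topological mixing of the frame flow on $X$, by thickening $yn_Q$ with small lower triangular matrices.

\begin{defi}
Let $\cX$ be $X_0$ or $X$, and let $T\geq3$. Let $p$ be a Lipschitz function on $\cX\times[0,1]$, bounded between two positive constants, with $\int_0^1p(y,s)\,ds=1$. The associated \emph{horocyclic walk} is the Markov chain that moves from $y$ to $yn_sb_t$, where $s$ has density $p(y,\cdot)$ and $t$ is independent and uniform in $[T,T+1]$. Its transition operator is denoted by $P$.

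A Borel subset of $\cX$ is \emph{$V$-null} if it meets every $V$-orbit in a set of length zero.
\end{defi}

After $k$ steps of the walk, the position is $yn_Sb_t$ with $S\in[0,2]$ and $kT\leq t\leq k(T+1)$.

\section{Proof of Theorem~\ref{main}}\label{secmain}

The proof rests on two propositions, which we admit for the moment. They are proved in Sections~\ref{secrigid} and~\ref{secsteer} respectively.

\begin{prop}\label{rigid}
A stationary probability measure of a horocyclic walk gives zero mass to every $V$-null set.
\end{prop}

\begin{prop}\label{steer}
Let $\Ent(w)>1$, and let $\eps,\ell>0$. If $t$ is large enough, then for every $y\in X_0$ and every interval $I$ of length $\ell$ there is $s\in I$ such that $|\psi_t(yn_s)-tw|\leq\eps t$.
\end{prop}

We also use Theorem~\ref{sharp}(i), which will be deduced from Proposition~\ref{steer} alone. A concave function is continuous in the interior of its domain, so it implies that $\{\Ent>1\}$ is open.

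\step{1}{There is $c_0>0$ such that, for every large $T_0$, some $C_0$ has the following property. For every $y\in X$ and every interval $I\subset[-2,2]$ of length $1/2$, there is $s\in I$ with}
\[
|\tau(yn_sb_{T_0})|\leq\max\big(|\tau(y)|-c_0T_0,\ C_0\big).
\]

\begin{proof}[Proof of Step 1]
Choose $c_0$ so that $\Ent>1$ on the sphere of radius $4c_0$. Apply Proposition~\ref{steer}, with $\eps=c_0$, to a finite $c_0$-net of this sphere. If $|\tau(y)|\geq4c_0T_0$, we get $s\in I$ such that $\tau(yn_sb_{T_0})-\tau(y)$ is within $3c_0T_0$ of $-4c_0T_0\,\tau(y)/|\tau(y)|$. Otherwise any $s$ will do.
\end{proof}

Fix a large $T_0$. Let $K$ be the set of $y_0\in X$ that admit a sequence $(y_{-j})_{j\geq0}$ with
\[
|\tau(y_{-j})|\leq C_0,\qquad y_{-j}\in y_{-j-1}\,n_{[-2,2]}\,b_{T_0}.
\]
This set is compact, and the rays of its points stay in a fixed compact set.

\step{2}{Each half of $xU$ accumulates on $K$. Moreover, there is $C_1$ such that for all $z\in K$ and $R\geq1$, we have $zn_s\in K$ for some $s$ with $R\leq|s|\leq C_1R$.}

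\begin{proof}[Proof of Step 2]
Take $t_k\to+\infty$ with $\tau(xa_{t_k})/t_k\to w$, and $\eps>0$ with $\Ent(-w/(1-\eps))>1$. Put $j_k=\lfloor\eps t_k/T_0\rfloor$. Proposition~\ref{steer} gives $s\in[1,2]$ such that
\[
\tau(xa_{t_k}n_sb_{t_k-j_kT_0})=o(t_k).
\]
From this point, apply Step~1 $j_k$ times. After $o(j_k)$ applications, all the points obtained satisfy $|\tau|\leq C_0$. The last one is $xa_{t_k}n_{S_k}b_{t_k}=xn_{e^{t_k}S_k}$, with $S_k\geq1/2$. These points accumulate on $K$. For the other half, take $s\in[-2,-1]$.

Now let $z=y_0\in K$ and $j\geq1$, and write $z=y_{-j}n_Sb_{jT_0}$. Start again from $y_{-j}$ and apply Step~1 $j$ times. Choose the first parameter at distance at least $1$ from the one that led to $y_{-j+1}$. We reach a point $y_{-j}n_{S'}b_{jT_0}\in K$ with $1/2\leq|S'-S|\leq5$. This point is $zn_{e^{jT_0}(S'-S)}$.
\end{proof}

\step{3}{Let $F\subset X$ be closed and non-empty. If $FU\subset F$ and $Fb_t\subset F$ for all $t\geq0$, then $F=X$.}

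\begin{proof}[Proof of Step 3]
Consider the walk on $X$ with $T=T_0$ and $p(y,s)$ proportional to $\exp(-\beta|\tau(yn_sb_T)|)$. For $\beta$ large, the mean of $|\tau(yn_sb_T)|$ exceeds its minimum over $s$ by at most $1$. By Step~1, as $T_0$ is large, the expectation of $|\tau|$ then decreases by at least $1$ in one step outside a compact set. The jumps are bounded. So the Ces\`aro averages of the walk started in $F$ keep a definite mass on a compact set. A vague limit point, once normalized, is a stationary probability measure $\pi$ carried by $F$.

By Lebesgue's theorem, the points of $F$ that are not density points of $F$ along $V$ form a $V$-null set. By Proposition~\ref{rigid}, this set is $\pi$-null. Put $f(y)=\Leb\{v\in[0,1]:yn_{iv}\in F\}$. The steps of the walk expand $V$ and send $F$ into itself. Hence $f\to1$ along almost every trajectory, and stationarity gives $f=1$ almost everywhere. Thus $F$ contains a square $yn_Q$, and Proposition~\ref{mix} gives $F=X$.
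\end{proof}

The accumulation set of either half of $xU$ is closed and $U$-invariant, and it meets $K$. Let $Y$ be a subset of it that is minimal for these three properties. Then $yU$ is dense in $Y$ for every $y\in Y\cap K$. Consider the closed semigroup
\[
\Sigma=\{l\in AN: Yl\subset Y\}\supset U.
\]
Since $AN$ normalizes $U$, an element $l\in AN$ belongs to $\Sigma$ as soon as $yl\in Y$ for one $y\in Y\cap K$.

\step{4}{The identity is not isolated in $\Sigma/U$.}

\begin{proof}[Proof of Step 4]
By Step~2, a point of $Y\cap K$ returns to $K$ at arbitrarily large horocyclic times, and these returns accumulate on some $y\in Y\cap K$. Since $\Gamma$ has no parabolic element, no horocycle is periodic. So we get $g_k\to\Id$ with $g_k\notin U$ and $yg_k\in Y$. If infinitely many $g_k$ lie in $AN$, we are done.

Otherwise, call $\sa,\sbb,\scc,\sd$ the entries of $g_k$, and set
\[
P_k(s)=\Big(\sa-s\scc-1,\ \im\big((\sbb-s\sd)\overline{(\sa-s\scc)}\big)\Big)\in\C\times\R .
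\]
This polynomial has degree at most $2$ and tends to $0$. It is not constant, because $g_k\notin AN$. Fix a small $\eps$, and let $R_k\to+\infty$ be the largest $R$ such that $|P_k|\leq\eps$ on $[-R,R]$. By Step~2, the interval $[-R_k,R_k]$ contains three return times of $y$ to $K$ at mutual distances at least $cR_k$. By interpolation, one of them, $s_k$, satisfies $|P_k(s_k)|\geq c\eps$.

Put $s_k'=-\re\frac{\sbb-s_k\sd}{\sa-s_k\scc}$ and $l_k=n_{-s_k}g_kn_{s'_k}$. The first column of $l_k$ is $(\sa-s_k\scc,\scc)$. Its upper right entry is $i/\overline{(\sa-s_k\scc)}$ times the second coordinate of $P_k(s_k)$. The quantities $R_k|\scc|$ and $R_k^2|\im(\sd\bar\scc)|$ are bounded and $\sd\to1$, so $R_k\im\,\scc\to0$. Along a subsequence, $l_k$ therefore converges to some $l\in AN\setminus U$ with $\dist(l,\Id)\leq C\eps$, and $yn_{s_k}$ converges to some $y'\in Y\cap K$. Since $yn_{s_k}l_k\in Y$, we get $y'l\in Y$, so $l\in\Sigma$.
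\end{proof}

\textit{End of the proof of Theorem~\ref{main}.} By Step~4, $\Sigma/U$ contains a one-parameter semigroup of $AN/U\simeq AV$. This is a half of $V$, or a half of $n_{iv}An_{-iv}$ for some $v$. Fix $y\in Y\cap K$.

In the first case, $Y$ contains $ya_tn_Qb_t$ for all $t$, or $ya_tn_{-Q}b_t$ for all $t$. The ray of $y$ is bounded, so $Y=X$ by Proposition~\ref{mix}.

In the second case, $Y'=Yn_{iv}$ is invariant under $U$ and under a half of $A$. If this half is $(b_t)_{t\geq0}$, then $Y'=X$ by Step~3. Otherwise, the bounded ray $(yn_{iv}a_t)_{t\geq0}$ has an accumulation point $z$, and $\overline{zAU}\subset Y'$. Step~3 again gives $Y'=X$. \qed

\section{Proofs of Theorem~\ref{sharp} and Corollary~\ref{dim}}

\begin{proof}[Proof of Theorem~\ref{sharp}(i)]
Let $w\in\partial\cC$, and choose $\theta\in\R^d$ with $\theta\cdot w=\max_{w'\in\cC}\theta\cdot w'=1$. Among the invariant measures whose cycle $w'$ satisfies $\theta\cdot w'=1$, the largest entropy is attained by an ergodic measure $\mu$. We may assume that this entropy is positive, and we must show that it is less than $1$.

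Fix $p_0\in M$. A loop is at least as long as the closed geodesic homotopic to it, so $|\theta\cdot k|\leq\dist(p_0,kp_0)$ for all $k\in\Z^d$. Hence
\[
f(p)=\inf_{k\in\Z^d}\big(\theta\cdot k+\dist(p,kp_0)\big)
\]
is finite and $1$-Lipschitz, and $f-\theta\cdot\tau$ is periodic. It is a tight map in the sense of \cite{FLM1}. Let $Z\subset G$ be the set of frames along whose whole geodesic $f$ increases at unit speed. It is closed and invariant under $\Gamma_0$, $A$ and the $m_\alpha$. The $\mu$-mean of $f(ya_1)-f(y)$ is $1$, so $Z$ contains the frames over the support of $\mu$. For $g\in Z$, put $Z_g=\{\zeta:gn_\zeta\in Z\}$.

We claim that $|1-\omega\zeta|\geq1$ whenever $\zeta\in Z_g$ and $g\bar n_\omega\in Z$. Use coordinates of the upper half-space in which $g=\Id$, and let $f$ vanish at the base point. Asymptotic geodesics of $Z$ carry the same values of $f$ in the limit. So $f(\zeta,\varrho)=\log\varrho$ on the vertical line above $\zeta$, and $f(\bar n_\omega a_t)=t$. The Lipschitz bound $f(p)\geq t-\dist(p,\bar n_\omega a_t)$ gives, as $t\to+\infty$,
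\[
\log\varrho\geq\log\frac{\varrho}{|1-\omega\zeta|^2+|\omega|^2\varrho^2}.
\]
Letting $\varrho\to0$ proves the claim.

The entropy is positive, so for almost every $g$ there are arbitrarily small $\omega\neq0$ with $g\bar n_\omega\in Z$. Along a subsequence, the discs $\{|1-\omega\zeta|<1\}$ converge to an open half-plane that has $0$ on its boundary and misses $Z_g$. Since $Z_{gn_\zeta}=Z_g-\zeta$, the conditional measure of $\mu$ on $gN$ is carried by the points of $Z_g$ that lie on the boundary of its closed convex hull.

On $Z$ we have $\theta\cdot\psi_t=-t+O(1)$. By Proposition~\ref{steer} with $w=0$, the set $Z$ contains no segment $gn_{[0,1]}$. By compactness of $X_0$ and invariance, there is $\eps>0$ such that every segment of length $\ell$ in $\C$ contains a point at distance at least $\eps\ell$ from $Z_g$. Outside a finite set, each point of a convex curve has a neighborhood where the curve turns by less than $\eps/10$. In such a neighborhood, every subarc of length $\ell$ contains a subarc of length $\eps\ell/2$ that misses $Z_g$. So the conditional measure is carried by a set of dimension less than $1$, and the entropy of $\mu$ is less than $1$.
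\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(ii)]
By upper semicontinuity, the opposites of the asymptotic cycles have a closed neighborhood $W$ with $\sup_W\Ent<\Delta$, for some $\Delta<1$. Let $K'\subset X$ be compact and invariant under the $m_\alpha$. If $xn_\zeta\in K'$ and $|\zeta|\leq e^t$, then
\[
\psi_t(xa_tn_{e^{-t}\zeta})=-\tau(xa_t)+O(1),
\]
which belongs to $tW$ for large $t$. By Proposition~\ref{ld}, these $\zeta$ form a set of area $O(e^{\Delta t})$. In polar coordinates, we get
\[
\int_0^{2\pi}\Leb\{s\geq1:xm_\alpha n_s\in K'\}\,d\alpha=\int_{|\zeta|\geq1}1_{K'}(xn_\zeta)\,\frac{d\zeta}{|\zeta|}<\infty .
\]
So for almost every $\alpha$, the orbit $xm_\alpha U$ spends a finite time in each compact set. It therefore leaves each compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(iii)]
Let $O\subset X$ be open and non-empty. The set of $\alpha$ such that $xm_\alpha U$ meets $O$ is open, and it suffices to show that it is dense. Let $I$ be a small open interval of angles. Choose a non-empty open set $O'$ with $O'm_\alpha\subset O$ for all $\alpha\in I$. Let $R$ be a time given by Proposition~\ref{mix} for $O'$ and the compact set $\{|\tau|\leq C_0\}$.

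Repeat the first argument of Step~2 of Section~\ref{secmain}, with $t_k-R$ as total time. Choose the first parameter in a small closed square of $\C\setminus\{0\}$ whose points have their argument in $I$. Proposition~\ref{ld} replaces Proposition~\ref{steer} for this choice, and it only requires $-w/(1-\eps)\in\cC$. We end in $\{|\tau|\leq C_0\}$, and Proposition~\ref{mix} then gives $\zeta$ with $\alpha=\arg\zeta\in I$ and $xn_\zeta\in O'$. Thus $xm_\alpha n_{|\zeta|}=xn_\zeta m_\alpha\in O$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dim}]
Let $\mathcal N\subset\partial\hh^3$ be the set of centers of non-dense horocycles. For $g\in G$, the ray $(gn_\zeta b_t)_{t\geq0}$ ends at $g\cdot\zeta$. If this point lies in $\mathcal N$, Theorem~\ref{main} shows that $\psi_t(gn_\zeta)/t$ belongs to the closed set $\{\Ent\leq1+\eps\}$ for all large $t$. By Proposition~\ref{ld} and \eqref{dist}, the $\zeta\in Q$ with this property at a large time $t$ are covered by $e^{(1+3\eps)t}$ discs of radius $e^{-t}$. Hence $\dim\mathcal N\leq1$.

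Conversely, by Theorem~\ref{sharp}(i) and continuity, there are points $w$ interior to $\cC$ with $\Ent(w)<1$ arbitrarily close to $1$. Consider the endpoints of the generic rays of an ergodic measure with cycle $w$ and entropy $\Ent(w)$. They form a set of dimension at least $\Ent(w)$, which is contained in $\mathcal N$ by Theorem~\ref{sharp}(ii).

The frames with a given endpoint form a $4$-dimensional fiber $\{xm_\alpha l: l\in AN\}$, and $AN$ normalizes $U$. Over the endpoints just described, almost every frame of the fiber thus has a non-dense horocycle. The usual product and slicing inequalities for Hausdorff dimension give the value $5$.
\end{proof}

\section{Proof of Proposition~\ref{steer}}\label{secsteer}

Fix $w$ with $\Ent(w)>1$ and a small $\eps>0$. We first treat most lines in most directions, then most lines in every direction, and finally every line. In this section, $C$ does not depend on $\eps$, $\delta$, $J$, $L$ or $T$.

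\step{1}{Let $J\geq1$ be an integer and $\delta>0$. For arbitrarily large $L$, there is a set $\Omega\subset X_0$ of Haar measure at least $1-\delta$ such that every $x$ within distance $e^{-2L}$ of $\Omega$ satisfies:}
\begin{itemize}
\item[$(*)$] \textit{for all $v\in[0,1]$ outside a set of length at most $\delta$, there is $s\in[-4,4]$ with $|\psi_{JL}(xn_{s+iv})-JLw|\leq3\eps JL$.}
\end{itemize}

\begin{proof}[Proof of Step 1]
Fix $\Delta\in(1,\Ent(w))$. Let $q$ be a large integer, put $\ell=\log q$, and divide $Q$ into $q^2$ equal squares. By Proposition~\ref{ld} and \eqref{dist}, for each $y\in X_0$ we can select $\lceil q^\Delta\rceil$ of them on which $|\psi_\ell(yn_\zeta)-\ell w|\leq\eps\ell$. We call them admissible for $y$. We will choose an integer $m_0$, then a much larger integer $m$, and put $L=m\ell$ and $\rho=q^{-m_0}$.

Fix $z\in X_0$. The squares of generation $k$ are the grid squares of side $q^{-k}$ in $[-2,2]^2$. Such a square, with lower left corner $\zeta_0$, is identified with $Q$ by
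\[
zn_{\zeta_0+q^{-k}\zeta}\,b_{k\ell}=(zn_{\zeta_0}b_{k\ell})\,n_\zeta .
\]
This defines its admissible children. Start from the Lebesgue measure $\mu_0$ on $[-2,2]^2$, and modify it for $k=0,1,2,\dots$ as follows. If the residue of $k$ modulo $m$ is less than $m_0$, do nothing. Otherwise, spread the mass of each square of generation $k$ uniformly over its admissible children. Let $\mu_j$ be the measure obtained after $jm$ operations. Adding the contributions of the generations, we get, for $m$ large,
\begin{equation}\label{supp}
|\psi_{JL}(zn_\zeta)-JLw|\leq2\eps JL\qquad\text{on the support of }\mu_J .
\end{equation}

Let $D$ be a square of generation $jm$ with $\mu_j(D)>0$. Restrict $\mu_{j+1}-\mu_j$ to $D$, divide by $\mu_j(D)$ and rescale to $Q$. The resulting signed measure $\sigma_D$ is a difference of two probability measures, each uniform on the grid squares of side $e^{-L}$. It gives mass $0$ to each grid square of side $\rho$. For a disc of radius $r$, the mass of $|\sigma_D|$ is $O_q(r^2)$ if $r\geq\rho$, and $O_q(\rho^2(r/\rho)^\Delta)$ if $r\leq\rho$. With $\pr_\alpha(\zeta)=\im(e^{-i\alpha}\zeta)$, we obtain
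\[
\int_0^\pi\|(\pr_\alpha)_*\sigma_D\|_{L^2}^2\,d\alpha=\iint\frac{d\sigma_D(\zeta)\,d\sigma_D(\zeta')}{|\zeta-\zeta'|}=O_{q,\Delta}(\rho^{1/3}).
\]
Indeed, the kernel $\min(|\zeta|^{-1},\rho^{-1/3})$ is $\rho^{-2/3}$-Lipschitz, so it contributes $O(\rho^{1/3})$ by cancellation on the squares of side $\rho$. The rest of the kernel lives on $|\zeta|\leq\rho^{1/3}$, and it contributes $O_{q,\Delta}(\rho^{1/3})$ because $\Delta>1$. Consequently, the function
\[
\mathcal E(\alpha)=\sum_{j<J}\sum_D\mu_j(D)\,\|(\pr_\alpha)_*\sigma_D\|_{L^1}
\]
has mean $O_{q,\Delta}(J\rho^{1/6})$. Choose $m_0$, independently of $z$ and $m$, so that $\mathcal E(\alpha)\leq\delta/2$ outside a proportion $\delta$ of the angles.

Take such an angle, and let $x=zm_\alpha g$ with $\dist(g,\Id)\leq e^{-2L}$. Put
\[
\Phi(\zeta)=\im\big((m_\alpha g)^{-1}\cdot\zeta\big)=\pr_\alpha(g'\cdot\zeta),\qquad g'=m_\alpha g^{-1}m_\alpha^{-1}.
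\]
On each square $D$ rescaled to $Q$, the map $g'$ is $O(e^{-2L})$-close to a translation in the $C^1$ norm. Up to this translation, it thus changes $\sigma_D$ by $O(e^{-L})$ in total variation. Summing over $j$ and $D$, we get
\[
\|\Phi_*\mu_J-\Phi_*\mu_0\|\leq\mathcal E(\alpha)+CJe^{-L}\leq\delta .
\]
The density of $\Phi_*\mu_0$ is at least $1$ on $[0,1]$. So the image under $\Phi$ of the support of $\mu_J$ covers $[0,1]$, up to a set of length $\delta$. If $\zeta$ is in this support and $(m_\alpha g)^{-1}\cdot\zeta=s+iv$, then $|s|\leq4$. Moreover, $\psi_{JL}(xn_{s+iv})=\psi_{JL}(zn_\zeta)+O(1)$ by \eqref{bruhat} and \eqref{dist}. Together with \eqref{supp}, this proves $(*)$.

Let $\Omega$ be the closed set of points whose whole $e^{-2L}$-neighborhood satisfies $(*)$. It contains a proportion at least $1-\delta$ of every circle $\{zm_\alpha\}_\alpha$, so its measure is at least $1-\delta$.
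\end{proof}

For $T>0$, put $E(y)=|\psi_T(y)-Tw|$ and
\[
B=\{y\in X_0: E(yn_s)>4\eps T\text{ for all }s\in[0,1]\}.
\]

\step{2}{Let $\delta>0$. For arbitrarily large $T$, the set $B$ meets every segment $yn_{i[0,1]}$ in a set of length at most $4\delta$.}

\begin{proof}[Proof of Step 2]
Put $t_1=3L/\kappa$ and $T=t_1+JL$. Choose $J$ so large that $|\psi_{t_1}-t_1w|\leq\eps JL$ everywhere, and take $L$ from Step~1. Apply Proposition~\ref{equi} to $\max(0,1-e^{2L}\dist(\cdot,\Omega))$. For $L$ large, the point $yn_\zeta b_{t_1}$ satisfies $(*)$ for a proportion at least $1-2\delta$ of the $\zeta\in[\frac14,\frac34]+i[0,1]$. So there is $s_0\in[\frac14,\frac34]$ such that $yn_{s_0+iv}b_{t_1}$ satisfies $(*)$ for a set of $v\in[0,1]$ of length at least $1-2\delta$. For such a $v$, we have $yn_{iv'}\notin B$ for a proportion at least $1-\delta$ of the $v'\in[v,v+e^{-t_1}]$. Averaging over $v$ bounds the required length by $3\delta+e^{-t_1}$.
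\end{proof}

Consider the horocyclic walk on $X_0$ with this $T$ and with $p(y,s)$ proportional to $\exp(-\beta E(yn_s))$, where $\beta=2/\eps$. Note that
\begin{equation}\label{lip}
|E(yn_\zeta)-E(y)|\leq Ce^T|\zeta| .
\end{equation}

\step{3}{Every stationary probability measure $\pi$ satisfies $\pi(B)\leq C_\eps\delta$, where $C_\eps$ depends neither on $T$ nor on $\delta$.}

\begin{proof}[Proof of Step 3]
Let $\pi'$ be the convolution of $\pi$ with a Gaussian measure on $V$. A $\pi'$-null set is the union of a $\pi$-null set and a $V$-null set. So $\pi\ll\pi'$ by Proposition~\ref{rigid}. It follows that the translates $\pi n_{iv}$ tend to $\pi$ in total variation as $v\to0$. The same is then true of $\pi_r=\frac1r\int_0^r\pi n_{iv}\,dv$ as $r\to0$.

Let $\mathbf s=(s_j,t_j)_{j\leq k}$ be a sequence of $k$ steps, with product $h\in AU$ and total duration $t$. Let $p_k(y,\mathbf s)$ be its probability density from $y$. Then
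\[
\pi_rP^k(B)=\iint\frac1r\int_0^rp_k(yn_{iv},\mathbf s)\,1_B(yhn_{ie^tv})\,dv\,d\mathbf s\,d\pi(y).
\]
Let $v$ vary in an interval of length $e^{-t}$. The position before the $j$-th step moves along $V$ by at most $e^{-(k-j+1)T}$. By \eqref{lip}, $\log p_k(yn_{iv},\mathbf s)$ therefore varies by at most $C\beta$. By Step~2, the indicator function is non-zero on a proportion at most $4\delta$ of the interval. For $k$ large, $[0,r]$ is covered by consecutive intervals of this length contained in $[0,2r]$. We get $\pi_rP^k(B)\leq8e^{C\beta}\delta$. Since $\pi P^k=\pi$, letting $r\to0$ concludes.
\end{proof}

\textit{End of the proof of Proposition~\ref{steer}.} If $y\notin B$, then \eqref{lip} gives
\[
\int_0^1e^{-\beta E(yn_s)}ds\geq c_\eps e^{-T-4\beta\eps T}.
\]
So the probability that $E(yn_s)>5\eps T$ is $O_\eps(e^{-T})$. Let $f(y)$ be the expectation of $|\tau(yn_sb_t)-\tau(y)-tw|$ for one step from $y$. This is a continuous function on $X_0$. For $T$ large, $f\leq6\eps T$ outside $B$, and $f\leq CT$ everywhere. Choose $\delta$ small in terms of $\eps$. Step~3 then gives $\int f\,d\pi\leq7\eps T$ for every stationary $\pi$.

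Limits of Ces\`aro averages of the walk are stationary, even when the starting point varies. By compactness, $\sum_{j<k}P^jf(y)\leq8\eps Tk$ for all large $k$ and all $y$. So from every $y$ some trajectory reaches a point $yn_Sb_{t'}$ with
\[
S\in[0,2],\qquad kT\leq t'\leq k(T+1),\qquad|\tau(yn_Sb_{t'})-\tau(y)-t'w|\leq8\eps Tk .
\]
Given a large $t$, take $k=\lfloor t/T\rfloor$. As $T$ is large in terms of $\eps$, we get $|\psi_t(yn_S)-tw|\leq9\eps t$. This settles the case $I=[0,2]$. For an interval $I$ of length $\ell$ with left end $s_0$, apply this case to $yn_{s_0}b_R$, where $2e^{-R}=\min(\ell,2)$. \qed

\section{Proof of Proposition~\ref{rigid}}\label{secrigid}

Write a stationary measure as $\pi_a+\pi_s$, where $\pi_a$ vanishes on $V$-null sets and $\pi_s$ is carried by one. Since $AU$ normalizes $V$, the measure $\pi_aP$ also vanishes on $V$-null sets. Hence $\pi_aP\leq\pi_a$, and equality follows because the masses agree. So $\pi_s$ is stationary. We may therefore assume that $\pi$ is an ergodic stationary probability measure carried by a $V$-null set, and look for a contradiction. Constants may now depend on the walk.

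Let $(y_j,s_j,t_j)_{j\in\Z}$ be the stationary process, with $y_j=y_{j-1}n_{s_j}b_{t_j}$. Put
\[
S=s_1+e^{-t_1}s_2+e^{-t_1-t_2}s_3+\cdots\in[0,2].
\]
Shifting the process multiplies $y_0n_S$ by $b_{t_1}$. Let $\nu$ be the law of $y_0n_Sb_\sigma$ under the suspension measure, in which $\sigma$ ranges over $[0,t_1)$. It is invariant and ergodic under $A$. Let $\nu_0$ be its projection to $X_0$.

The group $G$ acts on the space $\R^{4}$ of Hermitian matrices, and $H$ is the stabilizer of a vector $\mathbf e$. The first step is the only place where the assumption on $M_0$ enters directly.

\step{1}{There are $\kappa_1,\kappa_2>0$ with the following properties. Conditionally on $y_0$, the probability that $S$ lies in an interval $I$ is at most $C|I|^{\kappa_1}$. For every compact $\Omega\subset G$, every $\mathbf x\in\R^4$ and every $\rho>0$,}
\[
\nu_0\{\Gamma_0g: g\in\Omega,\ |g\mathbf e-\mathbf x|\leq\rho\}\leq C_\Omega\,\rho^{\kappa_2}.
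\]

\begin{proof}[Proof of Step 1]
Write $S=s_1+e^{-t_1}S'$, and let $|I|\leq1/4$. If $S\in I$, then $s_1$ lies in a given interval of length $1/2$, an event of probability at most $1-\frac12\inf p$. Also $S'$ lies in an interval of length at most $e^{T+1}|I|$ determined by the first step. Iterating gives the first claim.

Let $k$ be large and $\rho=e^{-Dk}$, where the constant $D$ is chosen below. By invariance, $\nu$ is also the law of $y_0n_Sb_{\sigma+k}$. So it suffices to fix $y_0$ and $\sigma\in[0,T+1]$, and to bound the probability that this point projects into the given set.

Lift the projection of $y_0$ to an element $g_0$ of a fixed compact subset of $G$. For each $S$ concerned, there is $\gamma_S\in\Gamma_0$ with
\[
\gamma_Sg_0n_Sb_{\sigma+k}\in\Omega,\qquad|\gamma_Sg_0\mathbf e-\mathbf x|\leq\rho .
\]
This element moves the origin of $\hh^3$ by at most $k+C$. So the elements $\gamma=\gamma_S^{-1}\gamma_{S'}$ have word length $O(k)$, and they satisfy $|\gamma g_0\mathbf e-g_0\mathbf e|\leq Ce^k\rho$.

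Stack the $4\times4$ matrices $\gamma-\Id$ into a single matrix. Its minors lie in a fixed number field and have height $e^{O(k)}$, so the non-zero ones are at least $e^{-Ck}$ in modulus. If the rank were $4$, Cramer's rule would give $|\gamma g_0\mathbf e-g_0\mathbf e|\geq e^{-C'k}$ for some $\gamma$. This is impossible for $D>C'+1$. So all the $\gamma$ fix a common non-zero vector.

The stabilizer in $G$ of such a vector either contains no loxodromic element or is conjugate to $H$. In both cases its intersection with $\Gamma_0$ is cyclic. Hence $\gamma_S$ takes $O(k)$ values. Each value confines $S$ to an interval of length $O(e^{-k})$. The probability is thus $O(ke^{-\kappa_1k})$.
\end{proof}

Elements of $i\,\mathfrak{sl}_2(\R)$ will be written $r=i\left(\begin{smallmatrix}r_0&r_+\\ r_-&-r_0\end{smallmatrix}\right)$. Every element of $G$ near $\Id$ has the form $\exp(r)h$, with $r$ small and $h\in H$ near $\Id$.

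\step{2}{For every small $\delta>0$, there are $c_*>0$ and a sequence $\rho_k\to0$ with the following property. For each $k$, every Borel set of $\nu$-measure greater than $1-c_*$ contains two points $z$ and $z'=z\exp(r)h$ such that}
\[
h\in H,\qquad\dist(h,\Id)\leq\delta,\qquad|r|\leq\rho_k,\qquad|r_0|+|r_-|\geq c_*\rho_k .
\]

\begin{proof}[Proof of Step 2]
By Step~1, $\nu_0$ is an average of non-atomic measures on $U$-orbits. So its entropy is positive, and its conditional measures on the $\bar N$-orbits have no atom. The same holds for $\nu$, which is locally dominated by $\nu_0$. Partition $\cX$ measurably into small pieces of $\bar N$-orbits. Choose $z$ according to $\nu$, and then $z\bar n_\omega$ according to the conditional measure on the piece of $z$. Both points have law $\nu$, and $\omega$ is small compared with $\delta$ and almost surely non-zero.

Suppose first that $\im\,\omega\neq0$ with positive probability. Then, for some $c>0$, we have $|\im\,\omega|\geq c$ with probability at least $3c$. The points $zb_k$ and $zb_k\bar n_{e^{-k}\omega}$ both have law $\nu$. They give the claim with $\rho_k=Ce^{-k}$, since here $r_-=e^{-k}\im\,\omega$ and $r_0=r_+=0$.

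Suppose now that $\omega$ is almost surely real. Take an open set $\Omega\subset G$ of diameter much smaller than $\delta$ whose image has positive $\nu$-measure. Lift $\nu$ to $\Omega$, normalize it, and push it forward by $g\mapsto g\mathbf e$. By Step~1, the entropy in bits of the resulting measure on dyadic cubes of side $2^{-k}$ is at least $\kappa_2k-C$. So for any $j$, there are infinitely many $k$ for which the conditional entropy of scale $2^{-k-j}$ given scale $2^{-k}$ is at least $\kappa_2j/2$.

Consider a set of measure greater than $1-c$ that has no two points at a distance between $2^{-k-j}$ and $2^{1-k}$. In each cube of side $2^{-k}$, it meets at most $16$ cubes of side $2^{-k-j}$. The conditional entropy is then at most $5+4jc$. This is less than $\kappa_2j/2$ when $j$ is large and $c$ is small.

For $g$ and $g\exp(r)h$ in $\Omega$, the distance between the two images of $\mathbf e$ is comparable to $|r|$. We thus get $c_1>0$ and $\rho_k\to0$ such that every set of $\nu$-measure greater than $1-c_1$ contains points $z$ and $z'=z\exp(r)h$ with $\dist(h,\Id)\leq\delta/2$ and $c_1\rho_k\leq|r|\leq\rho_k$.

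It remains to control the direction of $r$. Choose $c_2>0$ so that $|\omega|\geq c_2$ with probability greater than $1-c_1/2$. Let $\nu(Y)>1-c_1/4$. The points $z\in Y$ such that $z\bar n_\omega\in Y$ for some small real $\omega$ with $|\omega|\geq c_2$ form a set of measure greater than $1-c_1$. Take a pair $z,z'$ as above in this set. We also have
\[
z'=(z\bar n_\omega)\exp(r')\,\bar n_{-\omega}h,\qquad r'=\mathrm{Ad}(\bar n_{-\omega})r,\qquad r'_0=r_0+\omega r_+ .
\]
One of $|r_0|+|r_-|$ and $|r_0'|$ is at least $cc_2|r|$. So one of the pairs $(z,z')$ and $(z\bar n_\omega,z')$ works, after changing the constants.
\end{proof}

We now give the walk a clock, which advances by $t_j$ at the $j$-th step. Let $\mathcal F$ be the space of continuous functions on $\cX\times[0,T+1]$ that have a limit at infinity, with the uniform norm; if $\cX$ is compact, take all continuous functions. For $\varphi\in\mathcal F$, start the walk at $y$ with clock $t<0$, and stop it as soon as the clock is non-negative. Let $u_\varphi(y,t)$ be the expectation of $\varphi$ at the final position and clock. For $h=n_sb_t\in AU$, write $t(h)=t$.

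The durations are independent and uniform, so the clock visits a given interval of length $\eps$ with probability $O(\eps)$. Hence $u_\varphi$ is uniformly continuous in $t$. It is $C\|\varphi\|$-Lipschitz in $t$ when $\varphi$ depends on the position only. Moreover, for $h\in AU$ near $\Id$, the laws after one step from $(y,t)$ and from $(yh,t+t(h))$ are $O(\dist(h,\Id))$-close in total variation. So $u_\varphi(yh,t+t(h))$ is uniformly continuous in $(h,t)$ for $h$ in a compact set and $t$ very negative.

\step{3}{For $\nu$-almost every $z$,}
\begin{equation}\label{tail}
u_\varphi(zh,t+t(h))-u_\varphi(z,t)\longrightarrow0\qquad(t\to-\infty),
\end{equation}
\textit{uniformly for $h$ and $\varphi$ in compact subsets of $AU$ and $\mathcal F$. If $\varphi\geq0$ depends on the position only, then}
\begin{equation}\label{dom}
\limsup_{t\to-\infty}\int u_\varphi(z,t)\,d\nu(z)\leq C\int\varphi\,d\pi .
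\end{equation}

\begin{proof}[Proof of Step 3]
Fix $\varphi$ and $k$, and write $u=u_\varphi$ and $t'=t_1+\dots+t_k$. For $t<-k(T+1)$, the number $u(y_0,t)$ is the conditional expectation of $u(y_k,t+t')$ given $y_0$. Since $y_0$ and $y_k$ have the same law, for every $R>k(T+1)$,
\begin{align*}
&\int_{-R}^{-k(T+1)}\mathbb E\big(u(y_k,t+t')-u(y_0,t)\big)^2dt\\
&\qquad=\mathbb E\int_{-R}^{-k(T+1)}\big(u(y_k,t+t')^2-u(y_k,t)^2\big)\,dt\ \leq\ k(T+1)\|\varphi\|^2 .
\end{align*}
Let $R\to\infty$. By uniform continuity, \eqref{tail} holds at $\pi$-almost every point, for every $h$ in the support of the law of $k$ steps. As $k$ varies, these supports cover $\{n_sb_t:s\in[0,1],\ t\geq T(T+1)\}$.

Write $y_0=y_{-j}h_j$. Almost surely, $s_{-j+1}\in[\frac14,\frac12]$ for infinitely many $j$. For any $h\in AU$, both $h_j$ and $h_jh$ then belong to the above set for some $j$. Applying \eqref{tail} at $y_{-j}$ to these two elements gives \eqref{tail} at $y_0$ for $h$. Uniformity follows from the uniform continuity and the separability of $\mathcal F$. The set of points at which \eqref{tail} holds for all $h$ is $AU$-invariant, so it has full $\nu$-measure.

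By \eqref{tail} and the definition of $\nu$,
\[
\int u(z,t)\,d\nu\leq\int_0^{T+1}\!\!\int u(y,t-\sigma)\,d\pi(y)\,d\sigma+o(1).
\]
Let $I\subset(-\infty,0)$ be an interval of length $1$. By stationarity,
\[
\int_I\int u(y,t)\,d\pi\,dt\leq\mathbb E\Big[\varphi(y_0)\int_0^{T+1}\sum_{j\geq1}1_I(\sigma-t_0-\dots-t_{1-j})\,d\sigma\Big].
\]
The sum has at most one non-zero term, and \eqref{dom} follows.
\end{proof}

Take $z'=zg$, with $g=\exp(r)h$ as in Step~2 and $\rho=\rho_k$. From now on $S$ denotes a real parameter in $[0,3]$. Let $S'$ be the real number near $S$ such that $\re(g\cdot S')=S$. Put $f(S)=\im(g\cdot S')$, and let $\lambda(S)$ be the number $\lambda$ of \eqref{bruhat} for $\zeta=S'$. The graph of $f$ is an arc of the circle $\exp(r)\cdot\R$, so
\begin{equation}\label{quad}
f(S)=r_++2r_0S-r_-S^2+O(\rho^2)
\end{equation}
in the $C^1$ norm. We have $\log|\lambda|=O(\delta)$ and $\arg\lambda=O(\rho)$. For $t\geq0$, formula \eqref{bruhat} gives
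\begin{equation}\label{match}
g\,n_{S'}\,b_{t-2\log|\lambda(S)|}=n_Sb_t\cdot n_{ie^tf(S)}\,m_\alpha\,\bar n_\omega,\qquad\alpha=O(\rho),\quad\omega=O(e^{-t}).
\end{equation}

Let $\eta>0$ be small, and put $t_*=\log(\eta/\rho)$. Let $\varphi:\cX\to[0,1]$ be continuous with compact support, and put $\varphi_v(y,\sigma)=\varphi(yn_{ie^\sigma v})$. For $S\in[0,1]$ and $R>0$, set
\[
y=zn_Sb_R,\qquad y'=z'n_{S'}b_{R-2\log|\lambda(S)|},\qquad v(S)=e^{t_*}f(S).
\]

\step{4}{There is $C$, independent of $\delta$, $\eta$ and $\varphi$, such that for $R$ large enough, and then $\rho$ small enough, we have for all $S\in[0,1]$}
\[
\big|u_\varphi(y',R-t_*)-u_{\varphi_{v(S)}}(y,R-t_*)\big|\leq C\eta .
\]

\begin{proof}[Proof of Step 4]
We couple the walks started at $y$ and $y'$. When the first is at $y_j=zn_{S_j}b_{T_j}$, we want the second to be at
\[
y_j'=z'n_{S_j'}b_{T_j-2\log|\lambda(S_j)|}.
\]
By \eqref{match}, this means $y_j'=y_jg_j$ with $\dist(g_j,\Id)\leq C(\rho e^{T_j}+e^{-T_j})$.

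To keep this relation, a step $(s,t)$ of the first walk must be matched with the step $(s',t')$ given by \eqref{match} for $g_j$ in place of $g$. The map $(s,t)\mapsto(s',t')$ is $O(\dist(g_j,\Id))$-close to the identity in the $C^1$ norm, and $p$ is Lipschitz. So the matching can be realized except with probability $O(\dist(g_j,\Id))$. Sum over the steps with $R\leq T_j<t_*$. The coupling survives until the first walk stops, except with probability $O(\eta+e^{-R})$.

Since $S_j=S+O(e^{-R})$, the two clocks differ by $O(e^{-R})$. So both walks stop at the same step, except with probability $O(e^{-R})$. At that step, $T_j=t_*+\sigma$, where $\sigma$ is the final clock of the first walk. By \eqref{quad} and \eqref{match}, the point $y_j'$ is then within $O(e^{-R}+\rho/\eta)$ of $y_jn_{ie^\sigma v(S)}$. The uniform continuity of $\varphi$ concludes.
\end{proof}

\textit{End of the proof of Proposition~\ref{rigid}.} Choose $\delta$ so small that shifting the clock by $2\log|\lambda|$ changes $u_\varphi$ by at most $1/10$, for every $\varphi$ as above. Choose $\eta$ so small that the bound of Step~4 is at most $1/10$, and that $e^{T+1}|v(S)|\leq1$. Take $c_*$ and $\rho_k$ from Step~2. By \eqref{quad}, for $k$ large, $v([0,1])$ is an interval of length at least some $\ell_*>0$ that depends only on $c_*$ and $\eta$.

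Let $\eps$ be small compared with $c_*$ and $\ell_*$. There is a compact $V$-null set of $\pi$-measure greater than $1-\eps$. By Dini's theorem, we can choose $\varphi$ equal to $1$ on this set and such that
\begin{equation}\label{thin}
\int_{-1}^1\varphi(yn_{iv})\,dv\leq\eps\qquad\text{for all }y\in\cX .
\end{equation}
Fix $R$ as in Step~4. Apply \eqref{dom} to $1-\varphi$, together with Markov's inequality, and apply Egorov's theorem to \eqref{tail}. For $k$ large, we obtain a set of $\nu$-measure greater than $1-c_*$ on which:
\begin{itemize}
\item $u_\varphi(\cdot,-t_*)\geq9/10$;
\item at $t=-t_*$, the difference in \eqref{tail} is at most $1/10$ in modulus, for $\varphi$ and all the $\varphi_v$ with $|v|\leq1$, and for all $h=n_sb_{t'}$ with $|s|\leq2$ and $|t'-R|\leq1$.
\end{itemize}

Take $z$ and $z'$ in this set as in Step~2, and let $S\in[0,1]$. The properties of $z'$ and the choice of $\delta$ give $u_\varphi(y',R-t_*)\geq7/10$. Step~4 then gives $u_{\varphi_{v(S)}}(y,R-t_*)\geq6/10$. Finally, the second property at $z$ gives
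\[
u_{\varphi_v}(z,-t_*)\geq1/2\qquad\text{for all }v\in v([0,1]).
\]
The left side is the integral of $\varphi_v$ against a probability measure that does not depend on $v$. Integrating over $v$ and using \eqref{thin}, we get $\ell_*/2\leq\eps$. This contradicts the choice of $\eps$. \qed

\end{document}
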